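\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\mA}{{\mathbb A}}
\newcommand{\mC}{{\mathbb C}}
\newcommand{\mF}{{\mathbb F}}
\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mV}{{\mathbb V}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\SL}{{\rm SL}}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
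\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\title[The fundamental group of Shimura varieties]{The fundamental group of Shimura varieties in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the geometric fundamental group of the reduction modulo $p$ of Siegel, Hilbert and other non-compact Shimura varieties of higher rank is a prime-to-$p$ congruence group. We also prove that all stratified bundles on these varieties have finite monodromy.
\end{abstract}

\maketitle

\section{Introduction}

Shimura varieties of Hodge type have smooth models at the primes where the level is hyperspecial. Over the complex numbers their fundamental groups are arithmetic groups. This paper computes the fundamental groups of their special fibres in the non-compact case, where coverings could a priori be wildly ramified at infinity.

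Let $p$ be a prime, $k=\overline{\mF}_p$ and $W=W(k)$. We fix an embedding $W\subset\mC$. Let $(G,{\mathfrak D})$ be a Shimura datum of Hodge type, and let $G'$ be the derived group of $G$. Let $K=K_pK^p\subset G(\mA_f)$ be a compact open subgroup with $K_p$ hyperspecial and $K^p$ sufficiently small, in particular neat. The Shimura variety of level $K$ has a smooth canonical model over $W$, cf.\ \cite{Kis}, \cite{KM}. We denote by $\cX$ its neutral component and by $X=\cX_k$ the special fibre of $\cX$. The other components are obtained by conjugating $K^p$. We have
$$\cX(\mC)=\Gamma\backslash{\mathfrak D}^+,\qquad \Gamma=G(\mQ)_+\cap K\subset G'(\mQ).$$
Put $K'=K\cap G'(\mA_f)=K'_p\times K'^{\,p}$. Level structures prime to $p$ give finite \'etale coverings of $\cX$, and hence a homomorphism $\pi_1(X)\to K'^{\,p}$. The congruence subgroup problem in characteristic $p$ asks whether these coverings account for all coverings of $X$.

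For modular curves they do not. These curves are affine, so their fundamental groups are not even topologically finitely generated. Ihara \cite{Ih} characterized their level coverings by tameness together with a splitting condition at the supersingular points. In general, Grothendieck's specialization theory \cite{SGA1} shows that the \emph{tame} fundamental group of $X$ is a quotient of the profinite completion $\widehat\Gamma$. It also controls the fundamental groups of smooth compactifications, which are studied over $\mC$ in \cite{Sa}. It gives no information on wild coverings. To our knowledge the full group $\pi_1(X)$ has not been determined before, even for Siegel or Hilbert modular varieties.

If $G'$ is simply connected, let $C(G')=\ker(\widehat\Gamma\to K')$ be its congruence kernel.

\begin{mainthm}\label{T1}
Suppose that no $\mQ$-simple factor of $G_{\rm ad}$ is isomorphic to ${\rm PGL}_{2,\mQ}$.

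\smallskip
{\rm (i)} Every finite \'etale covering of $X$ is tamely ramified along the toroidal boundary and lifts uniquely to $\cX$. In particular $\pi_1(X)$ is a quotient of $\widehat\Gamma$.

\smallskip
{\rm (ii)} Suppose in addition that $G'$ is simply connected and that all its $\mQ$-simple factors are isotropic. If $p=2$, suppose that these factors are Weil restrictions of split symplectic groups. Then there is an exact sequence
$$C(G')\longrightarrow\pi_1(X)\longrightarrow K'^{\,p}\longrightarrow 1 .$$
In particular $\pi_1(X)=K'^{\,p}$ if $C(G')$ is trivial.
\end{mainthm}

The congruence kernel is trivial for $\Sp_{2g}$, $g\geq2$, over a totally real field \cite{BMS}, and for $\SL_2$ over a totally real field different from $\mQ$ \cite{Se}. More generally, suppose in (ii) that all factors have real rank at least $2$. Then $C(G')$ is central and finite. It is trivial if no factor is a unitary group over a non-commutative division algebra with an involution of the second kind, cf.\ \cite{Ra}, \cite{PR1}, \cite{PR2}. Thus $\pi_1(X)=K'^{\,p}$ for all Siegel and Hilbert modular varieties of dimension $>1$. For odd $p$ the same holds for ${\rm GSpin}(m,2)$ with $m\geq3$, and for hermitian forms of signature $(a,b)$, $a,b\geq2$, over an imaginary quadratic field.

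Our second result concerns stratified bundles, i.e., $\cO_X$-coherent modules over the sheaf of all differential operators. It does not use the congruence subgroup property.

\begin{mainthm}\label{T2}
Suppose that every $\mQ$-simple factor of $G_{\rm ad}$ is isotropic and has real rank at least $2$. Then every stratified bundle on $X$ becomes trivial on a finite \'etale covering. Thus stratified bundles on $X$ are equivalent to continuous finite-dimensional representations of $\pi_1(X)$ over the discrete field $k$.
\end{mainthm}

In the Siegel case we also obtain an analogue of superrigidity for families of abelian varieties. Let $\cA_g$ be the moduli stack over $k$ of principally polarized abelian varieties of dimension $g$. For $N\geq3$ prime to $p$, let $\cA_{g,N}$ be its connected covering of level $N$, and let ${\bf A}$ be the universal abelian scheme.

\begin{mainthm}\label{T3}
Let $g\geq2$ and let $p$ be arbitrary.

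\smallskip
{\rm (i)} We have $\pi_1(\cA_g)=\prod_{\ell\neq p}\Sp_{2g}(\mZ_\ell)$. The coarse moduli space of $\cA_g$ is simply connected.

\smallskip
{\rm (ii)} Let ${\bf B}$ be an abelian scheme over $\cA_{g,N}$. After replacing $N$ by a multiple prime to $p$, it is isogenous to ${\bf A}^r\times_k B_0$ for some $r\geq0$ and some abelian variety $B_0$ over $k$.
\end{mainthm}

The hypothesis of Theorem \ref{T1} means that the boundary of the minimal compactification has codimension at least $2$. This compactification is singular, so purity of the branch locus does not apply. In codimension at least $3$ the lifting statement can also be approached by cutting down to a complete surface and using the Lefschetz theory of \cite{SGA2}. That route is closed for Hilbert and Picard modular surfaces and for Siegel threefolds. We use instead a version of Koecher's principle, whose classical form can be found in \cite{FC}, \cite{La}. It bounds the poles of sections of logarithmic jet bundles independently of the order of the jets. Applied to Taylor expansions, it shows that all stratified bundles on $X$ are regular singular. For Theorem \ref{T2} we prove that their exponents are rational and then apply a theorem of Esnault and Srinivas \cite{ES}.

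\section{Some preliminaries}

Here we collect what we need about compactifications, specialization and stratified bundles. We put $n=\dim X$.

By \cite{MP}, Theorems 1--3, a suitable smooth cone decomposition gives a smooth projective toroidal compactification $\bar\cX$ of $\cX$ over $W$. Its boundary is a relative divisor with simple normal crossings, and it maps to the projective minimal compactification. Let $\bar X$ be the special fibre of $\bar\cX$, and let $D=\sum_iD_i$ be its boundary. Let $\pi:\bar X\to X^*$ be the induced birational morphism onto the image of $\bar X$. Since $W$ is strictly henselian, $\bar X$ is connected and the $D_i$ correspond bijectively to the boundary divisors of $\bar\cX_\mC$.

\begin{prop}\label{geometry}
Suppose that $G_{\rm ad}$ has no factor ${\rm PGL}_{2,\mQ}$. Then:

\smallskip
{\rm (N1)} $\dim\pi(D_i)\leq n-2$ for all $i$.

\smallskip
{\rm (N2)} Let $f:C\to\bar X$ be the normalization of an irreducible complete curve in $D$ which is contracted by $\pi$. Then $f^*\Omega^1_{\bar X}(\log D)$ is a successive extension of trivial line bundles.
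\end{prop}

\begin{proof}
Over $\mC$ the first assertion is \cite{BB}, Prop.\ 3.15. The image of a boundary divisor of $\bar\cX$ is an integral projective scheme which is flat over $W$. Its two fibres have the same dimension, so (N1) follows.

For (N2) we use the boundary charts, cf.\ \cite{MP}, \S\S4--5, and \cite{LS}, \S2.1. To a boundary stratum $Z$ of the minimal compactification there is attached a tower $\Xi\to B\to M$ of smooth $W$-schemes. Here $M$ is finite over $Z$, the scheme $B$ is a torsor under an abelian scheme over $M$, and $\Xi$ is a torsor over $B$ under a split torus $T$. The cone decomposition defines a torus embedding $\Xi\subset\bar\Xi$ which is smooth over $B$. The completion of $\bar\cX$ along the preimage of $Z$ is the quotient by a discrete group of the completion of $\bar\Xi$ along a union of strata. The closures of these strata are proper over $B$. The quotient map is a local isomorphism which respects the boundary divisors.

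Suppose that $\pi f(C)$ is a point of $Z$. The generic point of $C$ lifts to one of these strata, over a closed point of $M$. By properness $f$ lifts to $\bar\Xi$. The relative logarithmic cotangent bundle of $\bar\Xi$ over $W$ has a filtration whose quotients are the pull-backs of $\Omega^1_{M/W}$ and of $\Omega^1_{B/M}$, and $X^*(T)\otimes\cO$. All three are trivial on the fibres of $\bar\Xi\to M$.
\end{proof}

A small loop around the $i$-th boundary divisor of $\bar\cX(\mC)$ defines a non-trivial unipotent element $u_i\in\Gamma$, up to conjugacy. Let $U$ be the centre of the unipotent radical of a maximal proper $\mQ$-parabolic subgroup of $G'$. The cone decomposition is smooth with respect to the lattice $\Gamma\cap U(\mQ)$. The primitive generators of its rays are the loops around the corresponding divisors, cf.\ \cite{AMRT}, ch.\ III. A cone of maximal dimension therefore shows that
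\begin{equation}\label{basis}
\Gamma\cap U(\mQ)\ \text{ is generated by $\Gamma$-conjugates of the } u_i .
\end{equation}
A unipotent element of a compact subgroup of $G(\mQ_\ell)$ topologically generates a pro-$\ell$ group. Hence the closure of $u_i^{\mZ}$ in $K'$ is
\begin{equation}\label{closure}
\prod\nolimits_\ell u_i^{\mZ_\ell}\cong\widehat\mZ ,
\end{equation}
where the $\ell$-th factor lies in $G'(\mQ_\ell)$.

The following theorem is due to Grothendieck, cf.\ \cite{SGA1}, ch.\ XIII, and \cite{LO}, Appendix A. Its last assertion is the relative form of Abhyankar's lemma.

\begin{thm}\label{specialization}
Restriction is an equivalence between the finite \'etale coverings of $\cX$ and the finite \'etale coverings of $X$ which are tamely ramified along $D$. The homomorphism
$${\rm sp}:\widehat\Gamma=\pi_1(\cX_\mC)\longrightarrow\pi_1(\cX)$$
is surjective. For a Galois covering of $\cX$, the order of $u_i$ in the Galois group is prime to $p$ and equals the ramification index of the special fibre along $D_i$.
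\end{thm}

We turn to stratified bundles, following \cite{Gi} and \cite{Kin}. We call \'etale coordinates $t_1,\ldots,t_n$ near a point of $\bar X$ \emph{adapted} if some of them are local equations for the components of $D$ through this point and the others are units. Let $\partial^{[\beta]}$, $\beta\in\mZ_{\geq0}^n$, be the divided partial derivatives. The operators
$$\delta_\beta=t^\beta\partial^{[\beta]}$$
form an $\cO_{\bar X}$-basis of the ring $\cD(\log D)$ of logarithmic differential operators. We write $\delta_l^{(b)}=t_l^b\partial_{t_l}^{[b]}$. Note that $\delta_l^{(b)}(t^a)=\binom{a_l}{b}t^a$.

Let $\cP^m$ be the sheaf of logarithmic principal parts of order at most $m$. For its left $\cO_{\bar X}$-module structure it is locally free on monomials $\xi^\beta$, $|\beta|\leq m$. The right structure is given by $t_l\mapsto t_l(1+\xi_l)$. The powers of the augmentation ideal define a filtration of $\cP^m$ with quotients $\Sym^j\Omega^1_{\bar X}(\log D)$, on which the two structures agree. A stratified bundle $\cE$ on $X$ has Taylor maps
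$$\theta_m:\cE\longrightarrow\cE\otimes\cP^m|_X,\qquad \theta_m(e)=\sum\nolimits_{|\beta|\leq m}\delta_\beta(e)\otimes\xi^\beta .$$
They are independent of the coordinates and linear for the right structure.

Let $\eta_i$ be the generic point of $D_i$. We say that $\cE$ is \emph{regular singular} if for each $i$ its generic fibre contains an $\cO_{\bar X,\eta_i}$-lattice $\Lambda_i$ which is stable under $\cD(\log D)$. In this case the sections of $\cE$ whose germs lie in the $\Lambda_i$ form a reflexive coherent extension $\bar\cE$ of $\cE$ to $\bar X$. It is a $\cD(\log D)$-module, and it is locally free at all points of codimension at most $2$. On its locally free locus there is a canonical finite decomposition
$$\bar\cE|_{D_i}=\bigoplus\nolimits_{\alpha\in\mZ_p}F_\alpha ,$$
where $\delta_l^{(b)}$ acts on $F_\alpha$ by $\binom{\alpha}{b}$ if $t_l$ is an equation of $D_i$, cf.\ \cite{Gi}, \S3, and \cite{Kin}, \S4. The $\alpha$ with $F_\alpha\neq0$ are the \emph{exponents} along $D_i$. Under pull-back to a tame covering, the exponents are multiplied by the ramification index. A regular singular stratified bundle on the complement of a smooth divisor extends across this divisor as a stratified bundle if its exponents are integers, cf.\ \cite{Kin}, \S5.

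Finally we need the following theorem from \cite{ES}. The projective case is due to Esnault and Mehta \cite{EM}.

\begin{thm}\label{ESthm}
Let $V$ be a smooth open subvariety of a normal projective variety over $\overline{\mF}_p$ whose complement has codimension at least $2$. If $\pi_1(V)=\{1\}$, then every stratified bundle on $V$ is trivial.
\end{thm}

\section{The proof of Theorem 1}

We may assume that $D\neq\emptyset$. Up to and including Proposition \ref{tame} we use only the following: $\bar X$ is smooth and projective, $D$ has simple normal crossings, and $\pi$ is a birational morphism to a projective variety which satisfies (N1) and (N2).

Let $H$ be a very ample divisor class on $\bar X$, and let $H_0$ be the pull-back of a very ample class on $X^*$. Put $b_i=\dim\pi(D_i)$. By (N1) we can form the classes of $1$-cycles
$$\gamma_i=D_i\cdot H_0^{b_i}\cdot H^{n-2-b_i}.$$
They satisfy $H_0\cdot\gamma_i=0$ and $H\cdot\gamma_i>0$. The linear systems $|H_0|$ and $|H|$ have no base points. Hence, given a closed subset $S\subsetneq D_i$, we can represent $\gamma_i$ by an effective cycle on $D_i$ with no component in $S$. All components of such a cycle are contracted by $\pi$. Furthermore,
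\begin{equation}\label{moving}
E\cdot\gamma_i\geq0\quad\text{for every effective $\mQ$-divisor $E$ not containing } D_i .
\end{equation}

The first lemma is a quantitative form of the negativity of exceptional divisors. The argument goes back to Mumford \cite{Mu}.

\begin{lemma}\label{negativity}
There are positive integers $m_j$ with the following property. Let $Z=\sum_jz_jD_j$ be a $\mQ$-divisor and let $c\geq0$. If $Z\cdot\gamma_i\geq-c$ for all $i$, then $z_j\leq cm_j$ for all $j$.
\end{lemma}

\begin{proof}
Choose a reduced divisor $H'\in|H|$ which contains no $D_j$. Choose a hypersurface section of $X^*$ which contains the proper closed subset $\pi(H'\cup D)$. Its pull-back has the form $E+H'+E'$. Here $E=\sum_jm_jD_j$ with all $m_j>0$, and $E'$ is effective and contains no $D_j$. The pull-back has degree zero on each $\gamma_i$. By (\ref{moving}) we get
$$E\cdot\gamma_i\leq-H\cdot\gamma_i\leq-1 .$$
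Let $z=\max_jz_j/m_j$, and let $i$ be an index where the maximum is attained. We may assume that $z>0$. The divisor $zE-Z$ is effective and does not contain $D_i$. Thus $-c\leq Z\cdot\gamma_i\leq zE\cdot\gamma_i\leq-z$.
\end{proof}

We deduce our version of Koecher's principle.

\begin{prop}\label{koecher}
Let $\cL$ be a line bundle on $\bar X$. There is an integer $c$, depending only on $\cL$, such that
$$H^0(X,\cV)=H^0(\bar X,\cV(cD))$$
for every vector bundle $\cV$ on $\bar X$ which is a successive extension of bundles of the form $\cL\otimes\Sym^j\Omega^1_{\bar X}(\log D)$, $j\geq0$.
\end{prop}

\begin{proof}
Let $s\neq0$ be a section of $\cV$ over $X$. Let $z_j\in\mZ$ be its order of pole along $D_j$, and put $Z=\sum_jz_jD_j$. Then $s$ is a global section of $\cV(Z)$ which vanishes identically on no $D_i$. Represent $\gamma_i$ by an effective cycle on $D_i$ with no component in the zero locus of this section. Let $f:C\to\bar X$ be the normalization of a component.

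By (N2), the bundle $f^*\cV(Z)$ is a successive extension of copies of $f^*\cL(Z)$. It has a non-zero section, so $\deg f^*\cL(Z)\geq0$. Summing over the components, we get
$$Z\cdot\gamma_i\geq-\cL\cdot\gamma_i\quad\text{for all } i.$$
The right hand side does not depend on $\cV$ or $s$. Now apply Lemma \ref{negativity}.
\end{proof}

\begin{prop}\label{regular}
Every stratified bundle $\cE$ on $X$ is regular singular.
\end{prop}

\begin{proof}
Let $\cF$ be any torsion-free coherent extension of $\cE$ to $\bar X$. Choose line bundles $\cM$ and $\cN$ such that $\cF\otimes\cM$ is generated by global sections $s_1,\ldots,s_d$ and such that there is an injection $\iota:\cF\to\cN^{\oplus r}$.

We form $\cP^m\otimes\cM$ by means of the right structure of $\cP^m$ and regard it as a left module. Since $\theta_m$ is linear for the right structure, we obtain sections
$$(\theta_m\otimes{\rm id})(s_\nu)\in H^0(X,\cE\otimes\cP^m\otimes\cM).$$
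Applying $\iota$ gives $r$-tuples of sections of $\cN\otimes\cP^m\otimes\cM$ over $X$. Proposition \ref{koecher} applies to this bundle with $\cL=\cN\otimes\cM$. So the poles of all these sections are bounded by a constant $c$ which is independent of $m$.

Choose adapted coordinates at $\eta_i$ such that $t_1$ is an equation of $D_i$, and trivialize $\cM$ and $\cN$ there. The $s_\nu$ become generators $e_\nu$ of $\cF_{\eta_i}$. The bound on the poles says that
$$\iota(\delta_\beta(e_\nu))\in t_1^{-c}\,\cO_{\bar X,\eta_i}^{\oplus r}\quad\text{for all $\beta$ and }\nu .$$
Hence the $\delta_\beta(e_\nu)$ span a lattice. This lattice is the $\cD(\log D)$-module generated by the $e_\nu$, so it is stable.
\end{proof}

Kindler \cite{Kin} has shown that a finite \'etale covering is tame if and only if the associated stratified bundle is regular singular. We include a short proof of the implication we need.

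\begin{prop}\label{tame}
Every finite \'etale covering $Y\to X$ is tamely ramified along $D$.
\end{prop}

\begin{proof}
We may assume that $Y$ is connected. Choose adapted coordinates at $\eta_i$ as above. Let $w$ be a normalized discrete valuation of $k(Y)$ over $\eta_i$. Denote by $R$ its valuation ring, by $\varpi$ a uniformizer and by $\lambda$ the residue field.

The direct image of $\cO_Y$ is a stratified bundle. Its Taylor maps give a ring homomorphism
$$\theta:k(Y)\longrightarrow k(Y)[[\xi_1,\ldots,\xi_n]].$$
By Proposition \ref{regular}, the image of $\theta$ lies in $R[[\xi]][1/\varpi]$. On this ring the minimum of the valuations of the coefficients is a valuation $\tilde w$, because $\lambda[[\xi]]$ is a domain. The constant term of $\theta(y)$ is $y$, so $\tilde w(\theta(y))\leq w(y)$ for all $y\in k(Y)^\times$. Applying this to $y^{-1}$ as well, we find that equality holds. In particular the derivations $\delta_l=t_l\partial_{t_l}$ satisfy
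\begin{equation}\label{logder}
w(\delta_l y)\geq w(y)\quad\text{for all } y\in k(Y).
\end{equation}

Thus the $\delta_l$ induce derivations $\bar\delta_l$ of $\lambda$ over $k$. For $j\geq2$ we have $\bar\delta_j\bar t_j=\bar t_j\neq0$, and $\bar\delta_l\bar t_j=0$ if $l\neq j$. So $d\bar t_2,\ldots,d\bar t_n$ are linearly independent in $\Omega^1_{\lambda/k}$. This space has dimension $n-1$, since $k$ is perfect. Hence they form a basis. It follows that $\lambda$ is separable over $k(D_i)$, and that $\bar\delta_1=0$.

Write $t_1=\epsilon\varpi^e$ with $\epsilon\in R^\times$. Then
$$1=\frac{\delta_1t_1}{t_1}=\frac{\delta_1\epsilon}{\epsilon}+e\,\frac{\delta_1\varpi}{\varpi}.$$
The first summand lies in $\varpi R$, and $\delta_1\varpi/\varpi\in R$ by (\ref{logder}). Therefore $p$ does not divide $e$.
\end{proof}

\medskip
{\it Proof of Theorem \ref{T1} (i):} Combine Proposition \ref{geometry}, Proposition \ref{tame} and Theorem \ref{specialization}. \qed

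\medskip
From now on we identify $\pi_1(X)$ with $\pi_1(\cX)$. For part (ii) we have to show that no covering coming from level structures at $p$ survives specialization. This rests on the following fact from the theory of root groups.

\begin{lemma}\label{normal}
Let $O$ be the ring of integers of a finite unramified extension of $\mQ_p$. Let $\cH$ be an absolutely almost simple simply connected group scheme over $O$. Let $\alpha$ be the highest root with respect to a Borel subgroup and a maximal torus $T$ of it, both defined over $O$. If $p$ is odd, or if $\cH=\Sp_{2g}$, then $\cH(O)$ is generated by the conjugates of $U_\alpha(O)$.
\end{lemma}

\begin{proof}
For $\Sp_{2g}$ these conjugates are the transvections along unimodular vectors, and they generate the symplectic group of a local ring.

Let $p$ be odd, and let $J$ be the normal subgroup generated by $U_\alpha(O)$. The root $\alpha$ is Galois invariant, so it gives a homomorphism $\SL_2\to\cH$ over $O$. The image of $\SL_2(O)$ lies in $J$. In particular $h=\alpha^\vee(-1)\in J$.

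Let $V$ be the unipotent radical of the parabolic subgroup attached to $\alpha^\vee$. Every root $\beta\neq\alpha$ of $V$ satisfies $\langle\beta,\alpha^\vee\rangle=1$. Hence $V/U_\alpha$ is a vector group on which $h$ acts by $-1$. For $x\in V(O)$, the element $hxh^{-1}x^{-1}$ of $J$ is congruent to $x^{-2}$ modulo $U_\alpha(O)$. Since $2\in O^\times$, we get $V(O)\subset J$.

The relative root system of $\cH$ is irreducible. So every relative root has a conjugate under the relative Weyl group which is positive on $\alpha^\vee$. This Weyl group is represented in $\cH(O)$. Thus $J$ contains the $O$-points of all relative root groups.

By the Bruhat decomposition, these root groups and $T(O)$ generate $\cH(O)$. As $\cH$ is simply connected, $T$ is the product of the maximal tori of the rank one subgroups attached to the relative simple roots. These subgroups are Weil restrictions of $\SL_2$ or of the unramified ${\rm SU}_3$. For $\SL_2$ the diagonal matrices are products of elementary ones. For ${\rm SU}_3$, every unit $v$ whose trace is a unit is the corner entry of an upper unipotent element, since the norm is surjective on units. The associated Weyl element is antidiagonal with corner entry $v$. Every unit is a quotient of two such units, so quotients of these Weyl elements give all diagonal matrices. Hence $T(O)\subset J$.
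\end{proof}

\medskip
{\it Proof of Theorem \ref{T1} (ii):} By strong approximation, the map $\widehat\Gamma\to K'$ is surjective. Let $J\subset K'$ be the image of $\ker({\rm sp})$. It is a closed normal subgroup, and the cokernel of $C(G')\to\pi_1(X)$ is $K'/J$. The coverings of level prime to $p$ are \'etale over $\cX$, so $J\subset K'_p$. We have to prove equality.

By Theorem \ref{specialization}, the kernel of ${\rm sp}$ contains the pro-$p$ Sylow subgroup of the closure of $u_i^\mZ$ in $\widehat\Gamma$. By (\ref{closure}) it follows that $J$ contains the element $(u_i,1)$ of $K'_p\times K'^{\,p}$.

Write $G'$ as a product of groups $\Res_{F/\mQ}G_1$ with $G_1$ absolutely almost simple. Correspondingly $K'_p$ is a product of groups $\cH_v(O_{F_v})$, where $v$ divides $p$ and $\cH_v$ is a semisimple model of $G_{1,F_v}$. Fix one such factor. Since $G_1$ is isotropic, it has a maximal proper $F$-parabolic subgroup $P$. Let $U$ be the centre of the unipotent radical of $\Res_{F/\mQ}P$. By (\ref{basis}), the group $J$ contains the closure of $\Gamma\cap U(\mQ)$ in $K'_p$. This closure is $K'_p\cap U(\mQ_p)$.

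The group $P_{F_v}$ extends to a parabolic subgroup of $\cH_v$, which contains a Borel subgroup over $O_{F_v}$. The root group $U_\alpha$ of the highest root lies in the centre of the unipotent radical of $P_{F_v}$. Hence $U_\alpha(O_{F_v})\subset J$. By Lemma \ref{normal} we get $\cH_v(O_{F_v})\subset J$. Thus $J=K'_p$. \qed

\section{The proof of Theorem 2}

The next proposition again uses only the general assumptions of the last section. It is an analogue of Kashiwara's theorem \cite{Ka} on the quasi-unipotence of complex local systems along exceptional divisors.

\begin{prop}\label{rational}
The exponents of a stratified bundle $\cE$ on $X$ are rational numbers.
\end{prop}

\begin{proof}
By Proposition \ref{regular} we have a reflexive extension $\bar\cE$ which is a $\cD(\log D)$-module. For $m\geq1$, let $E_m$ be the set of rational sections of $\cE$ killed by all differential operators of order $<p^m$ which kill the constants. In adapted coordinates, $E_m$ is the common kernel of the $\delta_l^{(b)}$ with $0<b<p^m$. It is a vector space over $k(X)^{p^m}$.

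\medskip
\noindent{\it $1^{st}$ step: Local bases.}

\smallskip
Let $x\in\bar X$ be a point of codimension at most $2$, and choose adapted coordinates at $x$. The functions $a\mapsto\binom ab$, $0\leq b<p^m$, form a basis of the space of $\mF_p$-valued functions on $\mZ/p^m$. Hence the $\delta_l^{(b)}$ with $b<p^m$ generate an $\mF_p$-algebra which is isomorphic to the algebra of functions on $(\mZ/p^m)^n$. So the free module $\bar\cE_x$ is the sum of its simultaneous eigenspaces. By Nakayama's lemma it has a basis $(e_\nu)$ with
$$\delta_l^{(b)}e_\nu=\binom{a_{\nu l}}{b}e_\nu\qquad(b<p^m)$$
for certain integers $a_{\nu l}$, which we may change modulo $p^m$. By the Leibniz rule the sections
$$h_\nu=t_1^{-a_{\nu1}}\cdots t_n^{-a_{\nu n}}e_\nu$$
lie in $E_m$, and they form a basis of $E_m$ over $k(X)^{p^m}$. If $t_l$ is an equation of $D_j$, then $a_{\nu l}$ is congruent modulo $p^m$ to an exponent along $D_j$.

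\medskip
\noindent{\it $2^{nd}$ step: A residue formula.}

\smallskip
Fix $i$ and an exponent $\alpha$ along $D_i$. Let $r$ be the rank of $F_\alpha$. The line bundle $\det F_\alpha$ is defined outside a subset of codimension $2$ of the smooth variety $D_i$, so it extends to $D_i$. For divisors and line bundles on $D_i$, let $\deg$ denote the intersection number with $H_0^{b_i}H^{n-2-b_i}$. Let $S$ run through the irreducible components of the intersections $D_i\cap D_j$, $j\neq i$. We have
\begin{equation}\label{degrees}
\deg S\geq0,\qquad\sum\nolimits_{S\subset D_j}\deg S=D_j\cdot\gamma_i\quad(j\neq i).
\end{equation}
We claim that
\begin{equation}\label{residue}
\deg\det F_\alpha+r\alpha\,(D_i\cdot\gamma_i)+\sum\nolimits_S\beta_S\deg S=0\quad\text{in }\mZ_p ,
\end{equation}
where for $S\subset D_j$ the number $\beta_S$ is a sum of $r$ exponents along $D_j$.

Let $m$ be so large that distinct exponents along $D_i$ are distinct modulo $p^m$. Choose an integer $a\equiv\alpha \bmod p^m$. Let $Q$ be the image of $E_m\cap\bar\cE(aD_i)_{\eta_i}$ in $\bar\cE(aD_i)\otimes k(D_i)$. It is a vector space over $k(D_i)^{p^m}$.

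Let $x$ be a point of codimension one of $D_i$. We apply the first step at $x$, with $t_1$ an equation of $D_i$ and with $a-p^m<a_{\nu1}\leq a$. Let $I$ be the set of those $\nu$ for which $a_{\nu1}=a$. The restrictions of the $e_\nu$, $\nu\in I$, form a basis of $F_\alpha$ at $x$. An element $\sum_\nu f_\nu^{p^m}h_\nu$ of $E_m$ lies in $\bar\cE(aD_i)_{\eta_i}$ if and only if all $f_\nu$ are regular at $\eta_i$. The $h_\nu$ with $\nu\notin I$ map to zero in $Q$. So the images $\bar h_\nu$, $\nu\in I$, form a basis of $Q$.

The space $Q$ does not depend on $x$. Thus the exterior product of a basis of $Q$ is a non-zero rational section $\sigma$ of $\det F_\alpha\otimes\cO(raD_i)|_{D_i}$, which is well defined up to a $p^m$-th power in $k(D_i)^\times$. We compute its order at $x$ modulo $p^m$ by means of the $\bar h_\nu$. If $x$ lies on no other component of $D$, the order is $0$. If $x$ is the generic point of some $S\subset D_j$ and $t_2$ is an equation of $D_j$, the order is $-\sum_{\nu\in I}a_{\nu2}$.

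Taking the degree of the divisor of $\sigma$, we obtain (\ref{residue}) modulo $p^m$ for some family $(\beta_S)$ of the required kind. There are only finitely many such families. One of them therefore works for infinitely many $m$, which proves the claim.

\medskip
\noindent{\it $3^{rd}$ step: Conclusion.}

\smallskip
Let $\varphi:\mQ_p\to\mQ$ be a $\mQ$-linear map which vanishes on $\mQ$. Let $z_j$ be the maximum of $\varphi$ on the exponents along $D_j$, and put $Z=\sum_jz_jD_j$. For each $i$ choose an exponent $\alpha$ along $D_i$ with $\varphi(\alpha)=z_i$, and apply $\varphi$ to (\ref{residue}). We have $\varphi(\beta_S)\leq rz_j$ for $S\subset D_j$. By (\ref{degrees}) we get
$$0=rz_i\,(D_i\cdot\gamma_i)+\sum\nolimits_S\varphi(\beta_S)\deg S\leq r\,Z\cdot\gamma_i .$$
Lemma \ref{negativity} with $c=0$ shows that $\varphi\leq0$ on all exponents. The same is true for $-\varphi$. So every such $\varphi$ vanishes on the exponents, which means that they lie in $\mQ$.
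\end{proof}

\medskip
{\it Proof of Theorem \ref{T2}:} The hypothesis excludes factors ${\rm PGL}_{2,\mQ}$, so the results above apply. Let $\cE$ be a stratified bundle on $X$. By Proposition \ref{rational}, its exponents have a common denominator $N$ which is prime to $p$. By (\ref{closure}) and Theorem \ref{specialization} there is a connected Galois covering $Y\to X$, of level prime to $p$, whose ramification index $e_i$ along each $D_i$ is divisible by $N$.

Let $\bar Y$ be the normalization of $\bar X$ in $Y$. Choose a smooth open subvariety $V\subset\bar Y$ containing $Y$, with complement of codimension at least $2$, such that $V\setminus Y$ is a smooth divisor. The pull-back of $\cE$ to $Y$ has integral exponents. So it extends to a stratified bundle on $V$.

We show that $\pi_1(V)$ is finite. Let $\Delta\subset\Gamma$ be the normal subgroup generated by the $u_i^{e_i}$. Since $\Gamma$ is neat, we may regard it as a subgroup of $G_{\rm ad}(\mQ)$. Its intersections $\Gamma_j$ with the $\mQ$-simple factors of $G_{\rm ad}$ are irreducible lattices of real rank at least $2$, and $\prod_j\Gamma_j$ has finite index in $\Gamma$. Each factor is isotropic, so $\Delta\cap\Gamma_j$ is infinite by (\ref{basis}). By the normal subgroup theorem of Margulis (\cite{Ma}, ch.\ IV), an infinite normal subgroup of such a lattice has finite index. Hence $\Gamma/\Delta$ is finite.

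Now take a connected finite \'etale covering of $V$, restrict it to $Y$, and form its Galois closure over $X$. As $Y\to X$ is Galois, this closure still has ramification index $e_i$ along $D_i$. By Theorem \ref{T1} (i) and Theorem \ref{specialization}, its Galois group is a quotient of $\Gamma/\Delta$. So the degrees of the connected coverings of $V$ are bounded, and $\pi_1(V)$ is finite.

The universal covering $\tilde V\to V$ is therefore finite. The complement of $\tilde V$ in the normalization of $\bar Y$ in $\tilde V$ has codimension at least $2$. By Theorem \ref{ESthm} our stratified bundle becomes trivial on $\tilde V$. Thus $\cE$ is trivial on the finite \'etale covering $\tilde V\times_VY$ of $X$. \qed

\section{The proof of Theorem 3}

We write $\widehat\mZ^p=\prod_{\ell\neq p}\mZ_\ell$, and we trivialize $\widehat\mZ^p(1)$ by means of the embedding $W\subset\mC$.

\medskip
{\it Proof of Theorem \ref{T3} (i):} The Tate module of ${\bf A}$ gives a homomorphism $\pi_1(\cA_g)\to\Sp_{2g}(\widehat\mZ^p)$. Let $N$ be prime to $p$ and sufficiently divisible. By Theorem \ref{T1} and \cite{BMS}, this homomorphism maps $\pi_1(\cA_{g,N})$ isomorphically onto the principal congruence subgroup of level $N$. Since $\cA_{g,N}\to\cA_g$ is Galois with group $\Sp_{2g}(\mZ/N)$, it is an isomorphism.

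A connected Galois \'etale covering of the coarse space gives a finite quotient of $\pi_1(\cA_g)$ in which the automorphism groups of all $k$-points have trivial image. Consider the points $E\times E'$, where $\dim E'=g-1$ and $E$ is the reduction of an elliptic curve with complex multiplication by $\mZ[\zeta_4]$ or $\mZ[\zeta_6]$. Their automorphism groups contain conjugates of the standard generators of order $4$ and $6$ of $\SL_2(\mZ)\subset\Sp_{2g}(\mZ)$. These two elements generate $\Sp_{2g}(\mZ)$ as a normal subgroup, and $\Sp_{2g}(\mZ)$ is dense in $\Sp_{2g}(\widehat\mZ^p)$. So the quotient is trivial. \qed

\medskip
{\it Proof of Theorem \ref{T3} (ii):} Put $X=\cA_{g,N}$, fix a prime $\ell\neq p$, and let $\rho$ be the representation of $\pi_1(X)$ on $V_\ell{\bf B}$. By (i), we can shrink $\pi_1(X)$ into any given open subgroup by enlarging $N$. So we may assume that the image of $\rho$ is a torsion-free pro-$\ell$ group. For $\ell'\neq\ell$, the factor of $\pi_1(X)$ at $\ell'$ has an open pro-$\ell'$ subgroup. Its image is therefore finite, hence trivial.

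Thus $\rho$ is a continuous representation of an open subgroup of $\Sp_{2g}(\mZ_\ell)$. Its differential integrates to an algebraic representation of the simply connected group $\Sp_{2g}$. After enlarging $N$ again, $\rho$ is the restriction of this algebraic representation.

Choose a finite field $\mF_q$ over which $X$, ${\bf A}$, ${\bf B}$ and an ordinary point $x\in X$ are defined. For a dominant weight $\lambda=(\lambda_1\geq\ldots\geq\lambda_g\geq0)$, put $|\lambda|=\sum_j\lambda_j$. Let $\mV_\lambda\subset(V_\ell{\bf A})^{\otimes|\lambda|}$ be the lisse sheaf attached to the irreducible representation of highest weight $\lambda$. Over $\mF_q$ we have
$$V_\ell{\bf B}\cong\bigoplus\nolimits_\lambda\mV_\lambda\otimes M_\lambda ,$$
where $M_\lambda=\Hom_{\pi_1(X)}(\mV_\lambda,V_\ell{\bf B})$ is a representation of the Galois group of $\mF_q$.

Let $\mu$ be an eigenvalue of Frobenius on some $M_\lambda$. The fibre at $x$ shows that $\mu$ is an algebraic number. Let $v$ be any $p$-adic valuation of $\overline\mQ$ with $v(q)=1$. Since $x$ is ordinary, the Frobenius eigenvalues of ${\bf A}_x$ are $a_1,\ldots,a_g,q/a_1,\ldots,q/a_g$ with $v(a_j)=0$. The two extreme weights $\pm\lambda$ show that
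$$\mu\prod\nolimits_ja_j^{\lambda_j}\qquad\text{and}\qquad\mu\prod\nolimits_j(q/a_j)^{\lambda_j}$$
are Frobenius eigenvalues of ${\bf B}_x$. Hence both $v(\mu)$ and $v(\mu)+|\lambda|$ lie in $[0,1]$. We conclude that $|\lambda|\leq1$.

Suppose that $|\lambda|=1$. Then $v(\mu)=0$ for all $v$ above $p$. Moreover $\mu$ is a quotient of two Weil $q$-numbers. So it is a unit at all other finite places and has absolute value $1$ at all infinite places. Thus $\mu$ is a root of unity. Frobenius is semisimple on $V_\ell{\bf B}_x$, and therefore on $M_\lambda$. After enlarging $\mF_q$ we obtain
$$V_\ell{\bf B}\cong(V_\ell{\bf A})^{\oplus r}\oplus M_0 .$$
By Tate's theorem \cite{Ta}, the abelian variety ${\bf B}_x$ is isogenous to ${\bf A}_x^r\times B_0$ with $V_\ell B_0\cong M_0$. Hence ${\bf B}$ and ${\bf A}^r\times B_0$ have isomorphic rational Tate modules over the function field $\mF_q(X)$. By the isogeny theorem of Zarhin and Mori (\cite{MB}, ch.\ XII), their generic fibres are isogenous. The isogeny extends over the normal scheme $X$, cf.\ \cite{FC}, ch.\ I, Prop.\ 2.7. \qed

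\medskip
We close with an example which also shows the role of the excluded factor.

\begin{eg}
Let $F$ be a totally real field in which $p$ is unramified. Let $G\subset\Res_{F/\mQ}{\rm GL}_2$ be the subgroup of elements with rational determinant, and let $K$ be the principal congruence subgroup of a sufficiently divisible level $N$ prime to $p$. Then $X$ is a Hilbert modular variety of dimension $[F:\mQ]$, and the boundary of $X^*$ is a finite set of cusps. If $F\neq\mQ$, Theorem \ref{T1} and \cite{Se} give
$$\pi_1(X)=\ker\big(\SL_2(O_F\otimes\widehat\mZ^p)\longrightarrow\SL_2(O_F/N)\big).$$
By Theorem \ref{T2}, every stratified bundle on $X$ comes from a representation of a finite quotient of this group.

If $F=\mQ$, then $X$ is an affine curve and both conclusions fail. The equations $y^p-y=f$, $f\in\cO(X)$, give infinitely many wildly ramified coverings of degree $p$. If $f$ is a non-constant modular unit and $\alpha\in\mZ_p\setminus\mQ$, then the formal power $f^\alpha$ generates a stratified line bundle of infinite order.
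\end{eg}

\end{document}
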